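\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dv}{div}

\title[Asymptotics of fractional aggregation-diffusion]{Asymptotic resolution of global solutions\\ to fractional aggregation-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

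\begin{abstract}
We determine the long-time behavior of every global solution of the Keller--Segel equation with porous medium diffusion and Riesz or Newtonian attraction in the subcritical aggregation-dominated regime, in dimension $N\ge3$. With no assumption on symmetry, size or energy, the solution is bounded and splits in $L^1$ into at most one steady state and a Barenblatt profile. In the diffusion-dominated regime with $m\le 2$, we prove that all radial solutions converge to the steady state of the same mass.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the behavior as $t\to\infty$ of nonnegative solutions to
\begin{equation}\label{KS}
\partial_t\rho=\Delta\rho^m-\nabla\cdot(\rho\nabla u),\qquad u=(-\Delta)^{-s}\rho=W*\rho\qquad\text{in }\R^N,
\end{equation}
where $W(x)=c_{N,s}|x|^{2s-N}$ and
\[
N\ge3,\qquad 0<s\le1,\qquad m_S:=\frac{2N}{N+2s}<m\le2,\qquad m\ne m_c:=2-\frac{2s}N .
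\]
A \emph{global solution} is a weak solution with finite mass and second moment which is bounded on every finite time interval; see Definition \ref{def}.

Chan, Gonz\'alez, Huang, Mainini and Volzone \cite{CGHMV} proved that in this range \eqref{KS} has exactly one radially decreasing steady state $Q_\mu$ of each mass $\mu>0$; the case $s=1$ is classical. We write $\cB_\nu$ for the Barenblatt solution of $\partial_tf=\Delta f^m$ with initial datum $\nu\delta_0$, and we set $Q_0=\cB_0=0$. Our main result is that, in the \emph{aggregation-dominated regime}, these two families account for all global solutions.

\begin{theorem}\label{main}
Let $m_S<m<m_c$, and let $\rho$ be a global solution to \eqref{KS} of mass $M$. Then $\sup_{t\ge0}\|\rho(t)\|_\infty<\infty$. Moreover, there are $\mu\in[0,M]$ and a curve $\xi(t)=O(t^{1/(N+2-2s)})$ such that
\[
\lim_{t\to\infty}\big\|\rho(t)-Q_\mu(\cdot-\xi(t))-\cB_{M-\mu}(t)\big\|_{L^p(\R^N)}=0\qquad\text{for all }1\le p<\infty .
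\]
\end{theorem}

This is the kind of statement called soliton resolution for dispersive equations. It excludes blow-up in infinite time, oscillation between different steady states, and the coexistence of several of them. To our knowledge it is new also for $s=1$, where in dimension three it covers $6/5<m<4/3$.

Our second result concerns the \emph{diffusion-dominated regime}. There we show that a radial solution sends no mass to infinity.

\begin{theorem}\label{radial}
Let $0<s<1$ and $m_c<m\le2$, and let $\rho$ be a radially symmetric global solution to \eqref{KS} of mass $M$. Then $\int_{|x|>r}\rho(t)\le C/r$ for all $t,r>0$, and $\rho(t)\to Q_M$ in $L^p(\R^N)$ as $t\to\infty$, for all $1\le p<\infty$.
\end{theorem}

No monotonicity in $|x|$ is assumed in Theorem \ref{radial}. We have not been able to remove its symmetry assumption, so the convergence problem for general data with $m>m_c$ is not settled here. Nor do we determine which values of $\mu$ in Theorem \ref{main} are reached by nonstationary solutions.

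\subsection*{Steady states and earlier results on the dynamics}
The potential of a radial steady state solves the fractional plasma equation $(-\Delta)^su=c\,(u-\mathcal K)_+^{1/(m-1)}$, and $m>m_S$ means that its exponent is subcritical. For $m>m_c$ the steady states minimize the free energy. Their symmetry is proved in \cite{CHVY,CHMV}, and their uniqueness also in \cite{CCH,DYY}. Convergence to them was obtained by Kim and Yao \cite{KY} for radial solutions with $s=1$, by a comparison principle for the mass function which is not available for $s<1$, and in \cite{CHVY} for the logarithmic kernel in the plane. Shu \cite{Shu1,Shu2} treats weakly confining potentials on the line and radial solutions in the plane. See \cite{Deng} for quantitative convergence under other hypotheses, and \cite{LM} for recent work on the Cauchy problem.

For $m<m_c$ the free energy is unbounded below and solutions may blow up. Small solutions approach a Barenblatt profile \cite{LS,Be}. For $s=1$ the role of the steady states is discussed by Bian and Liu \cite{BL}. The results closest to Theorem \ref{main} that we know are those of Chen and Wang \cite{CW} and of Kimijima, Nakagawa and Ogawa \cite{KNO}, who separate global existence from blow-up for data whose energy lies below that of the steady state. Theorem \ref{main} has no such restriction.

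\subsection*{Strategy of the proofs}
A localized virial identity shows that global solutions are bounded. Concentration-compactness and the uniqueness theorem of \cite{CGHMV} then split $\rho(t)$ into $J$ steady states, whose mutual distances diverge, and a remainder. The main difficulty is that the remainder is small in the scaling-critical norm but may carry most of the mass, whereas the attraction between the steady states tends to zero. We control the remainder with a superharmonic test function that is constant near the steady states. An induction on scales gives a speed limit for their centers and shows that they move like attracting point masses. Two of them would therefore have to collide.

For Theorem \ref{radial} we construct a barrier for the \emph{Newtonian} potential of $\rho$, although the attraction is not Newtonian. The sign that this requires comes from the Hamiltonian of Cabr\'e and Sire \cite{CS}, which is used in \cite{FLS,CGHMV} to prove uniqueness.

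\subsection*{Organization of the paper}
Section \ref{prel} contains the basic estimates and the classification of steady states. Boundedness and the decomposition are proved in Section \ref{bdd}, and the bound $J\le1$ in Section \ref{one}. Sections \ref{rad} and \ref{dd} complete the proofs of Theorems \ref{main} and \ref{radial}.

\section{Preliminaries: solutions, a priori estimates and steady states}\label{prel}

Throughout the paper
\[
k=N-2s\ge1,\qquad a=N(m-1),\qquad q=\frac{N(2-m)}{2s}.
\]
Then $m>m_S\iff q<m\iff km<2a$, and $m<m_c\iff q>1\iff a<k$. The constants $c,C>0$ may depend on $N,s,m$ and on the solution. The letter $\beta$ denotes positive exponents depending only on $N,s,m$.

\subsection{Weak solutions}

\begin{definition}\label{def}
A \emph{global solution} is a nonnegative distributional solution $\rho\in C([0,\infty);L^1)$ of \eqref{KS}, $\rho\not\equiv0$, such that $\int|x|^2\rho(0)<\infty$ and $\rho\in L^\infty((0,T)\times\R^N)\cap L^2(0,T;H^1)$ for all $T<\infty$.
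\end{definition}

Splitting into low and high frequencies gives
\begin{equation}\label{fourier}
\|\nabla W*f\|_2\le\eps\|\nabla f\|_2+C_\eps\|f\|_1 .
\end{equation}
Hence the flux $\mathbf j=\rho\nabla u-\nabla\rho^m$ belongs to $L^2((0,T)\times\R^N)$, and the usual chain rule in $L^2(0,T;H^1)$ applies. The mass $M$ is conserved. Set
\[
\cU=\frac1{m-1}\int\rho^m,\qquad \cI=\frac12\int\rho u,\qquad \cF=\cU-\cI,\qquad \cD=\int\frac{|\mathbf j|^2}{\rho}.
\]
Testing with $u$ and with $(\rho+\eps)^{m-1}-\eps^{m-1}$, and letting $\eps\to0$, we obtain $\cF'=-\cD$.

For a Lipschitz vector field $X$ let
\[
\cS(X)=\int\rho^m\dv X-\frac k2\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,W(x-y)\rho(x)\rho(y).
\]
If $X$ is bounded, then $\cS(X)=\int\mathbf j\cdot X$. Consequently, after truncating $\psi$ if necessary,
\begin{equation}\label{weak}
|\cS(X)|\le\|X\|_\infty\sqrt{M\cD},\qquad \frac d{dt}\int\psi\rho=\cS(\nabla\psi)\quad\text{if }D^2\psi\in L^\infty .
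\end{equation}
When $\psi$ depends on time, one adds $\int\rho\,\partial_t\psi$. In particular
\begin{equation}\label{virial}
\frac12\frac d{dt}\int|x|^2\rho=\cS(x)=k\cF-(k-a)\cU .
\end{equation}

Let $W_\delta=\min\{W,c_{N,s}\delta^{-k}\}$. We apply Young's convolution inequality to $W-W_\delta$, and the equation to $\iint W_\delta\rho\rho$. For $t'\le t\le t'+1$ this gives
\begin{equation}\label{slow}
|\cI(t)-\cI(t')|\le C\delta^{\frac{2a}m-k}\big(\|\rho(t)\|_m^2+\|\rho(t')\|_m^2\big)+C\delta^{-k-1}\Big(\int_{t'}^t\cD\Big)^{1/2},
\end{equation}
where $2a/m-k>0$. Finally, if $m<m_c$, the Hardy--Littlewood--Sobolev and H\"older inequalities give, for $f\ge0$,
\begin{equation}\label{HLS}
\iint W(x-y)f(x)f(y)\le C\|f\|_{m_S}^2\le C\|f\|_q^{2-m}\int f^m .
\end{equation}

\subsection{Uniform bounds}
The next lemma follows Hedberg's splitting argument \cite{He}. We write $\cM$ for the Hardy--Littlewood maximal operator.

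\begin{lemma}\label{hedberg}
Let $0\le f\in L^1\cap L^\infty\cap H^1$, $\gamma\ge1$ and $1\le p\le2$. For a.e. $x$ and all $\delta>0$,
\begin{equation}\label{H1}
f^{\gamma-1}|\nabla W*f|\le C\delta^{2s}\cM|\nabla f^\gamma|+Cf^{\gamma-1}\delta^{2s-1-N/p}\|f\|_p,
\end{equation}
with $C$ independent of $\gamma$. If $m<m_c$, then
\begin{equation}\label{H2}
f^{2-m}|\nabla W*f|\le C\|f\|_q^{2-m}\cM|\nabla f|\qquad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
For $g\in H^1$ and a.e. $x$, the mean of $|g-g(x)|$ over $B_r(x)$ is at most $Cr\cM|\nabla g|(x)$. Since $\nabla W$ is odd,
\[
\nabla W*f(x)=\int_{|z|<\delta}\nabla W(z)\big(f(x-z)-f(x)\big)\,dz+\int_{|z|>\delta}\nabla W(z)f(x-z)\,dz .
\]
In the first integral we use $f(x)^{\gamma-1}|f(y)-f(x)|\le|f^\gamma(y)-f^\gamma(x)|$ and sum over dyadic annuli. In the second we use H\"older's inequality. This proves \eqref{H1}.

Similarly, $f\le C\delta\cM|\nabla f|+C\delta^{-N/q}\|f\|_q$. Choose $\delta=\delta(x)$ so that these two terms are equal. Then $f^{2-m}\le C\delta^{-2s}\|f\|_q^{2-m}$, while \eqref{H1} with $\gamma=1$ and $p=q$ gives $|\nabla W*f|\le C\delta^{2s}\cM|\nabla f|$.
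\end{proof}

\begin{lemma}\label{moser}
If a global solution satisfies $\sup_t\|\rho(t)\|_m<\infty$, then $\sup_t\|\rho(t)\|_\infty<\infty$. If in addition $m<2$, or $m=2$ and $\sup_t\int|x|^{1/2}\rho(t)<\infty$, then
\begin{equation}\label{grad}
\sup_{t\ge0}\int_t^{t+1}\|\nabla\rho\|_2^2<\infty .
\end{equation}
\end{lemma}

\begin{proof}
We use Alikakos' iteration \cite{Al}. Let $r\ge m+1$, $\gamma=(r+m-1)/2$ and $g=\rho^\gamma$. Then
\begin{equation}\label{Lr}
\frac d{dt}\int\rho^r=\frac{r(r-1)}{\gamma^2}\Big(-m\|\nabla g\|_2^2+\gamma\int\rho^{\gamma+1-m}\nabla g\cdot\nabla u\Big).
\end{equation}
By \eqref{H1} with $p=m$ and $\delta^{2s}=\eps(1+\rho(x))^{m-2}$,
\[
\rho^{\gamma+1-m}|\nabla u|\le C\eps\cM|\nabla g|+C\eps^{-\beta}(\rho+\rho^{q/N}g).
\]
H\"older's inequality gives $\|\rho^{q/N}g\|_2\le C\|g\|_\nu$ with $\frac1\nu=\frac12-\frac q{Nm}$, and $2\le\nu<\frac{2N}{N-2}$ because $q<m$. Take $\eps=c/\gamma$. We have $\int\rho^r\le M+\|g\|_2^2$, and $\|g\|_2^2+\|g\|_\nu^2\le\eta\|\nabla g\|_2^2+C\eta^{-\beta}\|g\|_1^2$ for $0<\eta<1$. Therefore
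\[
\frac d{dt}\int\rho^r+\int\rho^r\le Cr^\beta\Big(1+\int\rho^\gamma\Big)^2 .
\]
Put $r_j=2^j+m-1$ and $Y_j=1+\sup_t\int\rho^{r_j}$. Then $Y_0<\infty$ and $Y_{j+1}\le\max\{C^{2^{j+1}},C^{j+1}Y_j^2\}$. Hence $Y_j^{1/2^j}$ is bounded, and so is $\|\rho(t)\|_\infty$.

For \eqref{grad}, use \eqref{Lr} with $r=3-m$ and $\gamma=1$, together with \eqref{fourier}. If $m=2$, use instead $\frac d{dt}\int\rho\log\rho=-2\|\nabla\rho\|_2^2+\int\nabla\rho\cdot\nabla u$. The entropy is bounded thanks to the moment assumption.
\end{proof}

\begin{remark}
Lemma \ref{hedberg} holds uniformly for the kernels $(|x|^2+\eps^2)^{-k/2}$, and the computation with $r=m+1$ gives a bound for short times. Thus the usual regularization produces solutions in the class of Definition \ref{def} from any bounded datum with finite mass and second moment, for as long as $\|\rho(t)\|_\infty$ stays finite. Neither this fact nor uniqueness for the Cauchy problem is used below.
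\end{remark}

\subsection{Steady states}
We rely on the following result. For $s<1$ it is \cite[Theorem 1.1 and Section 5.2]{CGHMV}, and for $s=1$ see \cite{FW,BL}.

\begin{theorem}[\cite{CGHMV}]\label{uniq}
For each $\mu>0$ there is exactly one bounded radially decreasing function $Q_\mu$ of mass $\mu$ such that $\frac m{m-1}Q_\mu^{m-1}=(W*Q_\mu-\mathcal K)_+$ for some $\mathcal K\ge0$. It has compact support.
\end{theorem}

The symmetry theorem of \cite{CHMV} is stated for $m>m_c$, so we include a proof of the version we need. It is an infinitesimal form of the Steiner symmetrization argument of \cite{CHVY}.

\begin{proposition}\label{steady}
Let $0\le f\in L^1\cap L^\infty\cap H^1$ have mass $\mu>0$ and satisfy $\nabla f^m=f\,\nabla W*f$. Then $f$ is a translate of $Q_\mu$.
\end{proposition}

\begin{proof}
Write $u=W*f$ and $x=(x_1,x')$. For a.e. $x'$ the function $f(\cdot,x')$ is integrable and locally absolutely continuous. Let $I$ range over the connected components of the sets $\{f(\cdot,x')>h\}$, $h>0$, regarded as segments in $\R^N$. Give this family the measure $d\sigma=\sum_I dh\,dx'$, so that $\int f\varphi=\int(\int_I\varphi)\,d\sigma(I)$. Let $c_I$ be the first coordinate of the midpoint of $I$.

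On $I$ we have $\partial_1u=\frac m{m-1}\partial_1f^{m-1}$, and $f=h$ at both endpoints. So $\int_I\partial_1u=0$. Put $F_\delta(I,I')=\int_I\int_{I'}\partial_1W_\delta(x-y)$. Since $\nabla W_\delta*f\to\nabla u$ in $L^2$ and $F_\delta$ is antisymmetric,
\[
0=2\int\arctan c_I\Big(\int_I\partial_1u\Big)d\sigma=\lim_{\delta\to0}\iint(\arctan c_I-\arctan c_{I'})F_\delta(I,I')\,d\sigma\,d\sigma .
\]
Now $F_\delta(I,I')$ is the derivative at $c_I-c_{I'}$ of a convolution of three symmetric nonincreasing functions on $\R$. The integrand is therefore nonpositive. If $c_I\ne c_{I'}$, it is negative and independent of $\delta$ once $\delta$ is smaller than the distance between the two lines. By Fatou's lemma $c_I$ is $\sigma$-a.e. constant.

Hence $f$ is symmetric decreasing about a hyperplane orthogonal to any given direction, and so it is radially decreasing about a point. The same then holds for $u$, which is continuous and vanishes at infinity. The set $\{f>0\}$ is a ball or $\R^N$, and on it $u-\frac m{m-1}f^{m-1}$ equals a constant $\mathcal K$. Approaching its boundary, or infinity, we find that $\mathcal K\ge0$ and that $u\le\mathcal K$ outside the set. Theorem \ref{uniq} applies.
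\end{proof}

If $m<m_c$, scaling gives $Q_\mu(x)=\mu^{-1/(q-1)}Q_1(\mu^{-q/(N(q-1))}x)$, and \eqref{virial} gives $k\cF[Q_\mu]=(k-a)\cU[Q_\mu]$. Therefore
\begin{equation}\label{scaling}
\|Q_\mu\|_q=\|Q_1\|_q,\qquad \|Q_\mu\|_\infty=\mu^{-\frac1{q-1}}\|Q_1\|_\infty,\qquad \cF[Q_\mu]=\mu^{-\frac{m-q}{q-1}}\cF[Q_1]>0 .
\end{equation}
In this case we fix $R\ge2$ such that all $Q_\mu$ with $\mu\le M$ are supported in $B_R$.

\begin{lemma}\label{good}
Let $\rho$ be a bounded global solution satisfying \eqref{grad}. There are $\tau_n\in[n,n+1]$ such that $f_n=\rho(\tau_n)$ is bounded in $H^1$ and
\begin{equation}\label{near}
\sup_{t\in[n,n+1]}\Big(\|\rho(t)-f_n\|_{H^{-1}}+\Big|\int\rho(t)^m-\int f_n^m\Big|\Big)\to0 .
\end{equation}
Moreover, every weak limit of translates of a subsequence of $f_n$ is a translate of some $Q_\mu$, $\mu\ge0$.
\end{lemma}

\begin{proof}
The energy is bounded below, so $\int_0^\infty\cD<\infty$. Choose $\tau_n$ with $\cD(\tau_n)\to0$ and $\|\nabla\rho(\tau_n)\|_2\le C$. Then \eqref{near} follows from $\|\mathbf j\|_2^2\le C\cD$, from \eqref{slow} and from $\cU=\cF+\cI$. Weakly convergent translates converge strongly in $L^2_{\rm loc}$, and the gradients of their potentials converge weakly in $L^2$ by \eqref{fourier}. As $\mathbf j(\tau_n)\to0$ in $L^2$, Proposition \ref{steady} applies to any nonzero limit.
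\end{proof}

\section{Boundedness and decomposition of global solutions}\label{bdd}

In Sections \ref{bdd}--\ref{rad} we assume that $m_S<m<m_c$ and that $\rho$ is a global solution.

\begin{proposition}\label{bounded}
We have $\sup_t\|\rho(t)\|_\infty<\infty$, and \eqref{grad} holds.
\end{proposition}

\begin{proof}
If $\cF(t)<0$ for some $t$, then \eqref{virial} makes the second moment negative in finite time. Thus $0\le\cF\le\cF(0)$ and $\int_0^\infty\cD<\infty$.

We claim that there is a constant $A$ such that $\cU(t)\le A$ at a.e. time with $\cD(t)\le1$. Tile $\R^N$ by unit cubes $P$, and let $P^*$ be the concentric cube of side $3$. Call $P$ \emph{heavy} if $\int_{P^*}\rho^q>\eps$. By interpolation, the number of heavy cubes is at most $C_\eps\cU^\theta$, where $\theta=\frac{q-1}{m-1}<1$. Let $E_i\subset\R$ be the union of the projections on the $i$-th axis of the cubes $P^*$ with $P$ heavy. Define
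\[
X_i(x)=|E_i\cap(-\infty,x_i)|,\qquad Y(x)=x-X(x).
\]
Then $\|X\|_\infty\le C_\eps\cU^\theta$. The field $Y$ is $1$-Lipschitz, has nonnegative divergence, and is constant on $P^*$ whenever $P$ is heavy. We separate the pairs with $|x-y|\ge1$ and use \eqref{HLS} to get
\[
\cS(Y)\ge-CM^2-C\sum_{P\text{ not heavy}}\iint_{P^*\times P^*}W\rho\rho\ \ge\ -C-C\eps^{2s/N}\cU .
\]
By \eqref{weak} and \eqref{virial},
\[
(k-a)\cU=k\cF-\cS(X)-\cS(Y)\le C+C_\eps\cU^\theta\sqrt{\cD}+C\eps^{2s/N}\cU .
\]
Choosing $\eps$ small proves the claim.

Fix $\delta$ so that the first term on the right of \eqref{slow} is at most $1/4$ when $\cU(t),\cU(t')\le A+1$. Let $t'$ be large, with $\cU(t')\le A$. For $t\in[t',t'+1]$, as long as $\cU(t)\le A+1$, we have
\[
\cU(t)\le\cU(t')+|\cI(t)-\cI(t')|\le A+\tfrac12 .
\]
By continuity this holds on the whole interval. Since $\int_0^\infty\cD<\infty$, every large $t$ lies in such an interval. Lemma \ref{moser} concludes the proof.
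\end{proof}

\begin{proposition}\label{decomp}
There are an integer $J\ge0$, a number $\mu_0>0$, and Lipschitz functions $x_j(t)\in\R^N$ and $\mu_j(t)\in[\mu_0,M]$, $1\le j\le J$, such that as $t\to\infty$
\[
\dot x_j\to0,\qquad |x_i-x_j|\to\infty\ \ (i\ne j),\qquad \Big\|\rho(t)-\sum_{j=1}^JQ_{\mu_j(t)}(\cdot-x_j(t))\Big\|_p\to0\ \ (1<p<\infty).
\]
\end{proposition}

\begin{proof}
Take any subsequence of the sequence $f_n$ of Lemma \ref{good}. By \eqref{scaling} and Proposition \ref{bounded}, every nonzero weak limit of translates has mass at least some $\mu_0>0$. We successively extract mutually diverging sequences $x_j^n$ with $f_n(\cdot+x_j^n)\rightharpoonup Q_{\mu_j}\ne0$. Since $\sum\mu_j\le M$, the process stops. The remainder $f_n-\sum Q_{\mu_j}(\cdot-x_j^n)$ is bounded in $H^1\cap L^1\cap L^\infty$, and all its translates tend weakly to zero. By Lions' lemma \cite[Lemma I.1]{Li} and interpolation, it tends to zero in $L^p$ for $1<p<\infty$.

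Let $t_n\in[n,n+1]$. By \eqref{near}, $\rho(t_n,\cdot+x_j^n)\rightharpoonup Q_{\mu_j}$ and $\int\rho(t_n)^m\to\sum\int Q_{\mu_j}^m$. Lower semicontinuity on each ball $B_R(x_j^n)$ and uniform convexity show that $\rho(t_n)-\sum Q_{\mu_j}(\cdot-x_j^n)\to0$ in $L^m$, and hence in $L^p$ for $1<p<\infty$.

It follows that $\sup_{t\in[n,n+1]}\|\rho(t)-\rho(n)\|_m\to0$. By \eqref{scaling}, it also follows that every limit point of the continuous function $t\mapsto\|\rho(t)\|_q^q/\|Q_1\|_q^q$ is an integer, equal to the number of profiles. So this number $J$ does not depend on the subsequence. We may therefore choose $x_j(n)$ and $\mu_j(n)$ for all integers $n$ so that the last two assertions hold along the integers. After relabelling inductively, $|x_j(n+1)-x_j(n)|+|\mu_j(n+1)-\mu_j(n)|\to0$. We interpolate linearly.
\end{proof}

In particular,
\begin{equation}\label{dust}
\|\rho(t)\|_{L^q(\Omega(t))}\to0,\qquad\text{where }\Omega(t)=\R^N\setminus\bigcup_jB_R(x_j(t)).
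\end{equation}

\section{Motion of the centers: at most one steady state survives}\label{one}

Assume that $J\ge1$. Let $d(t)=\min_{i\ne j}|x_i(t)-x_j(t)|$ and $d_*(t_0)=\inf_{t\ge t_0}d(t)$. Both equal $+\infty$ if $J=1$. Put $L=16J^2$, and let $A_0$ be a large constant depending only on $J$. We say that $r\ge R$ is \emph{admissible from $t_0$} if $d_*(t_0)\ge A_0r$ and
\[
|x_j(t)-x_j(t')|\le r\qquad\text{for all $j$ and all }t,t'\ge t_0\text{ with }|t-t'|\le r^{k+2}.
\]
For such $r$ and for $t\ge t_0$ we set
\[
z_j(t)=r^{-k-2}\int_t^{t+r^{k+2}}x_j,\qquad \delta(t,x)=\min_j|x-z_j(t)|,
\]
so that $|z_j-x_j|\le r$ and $|\dot z_j|\le r^{-k-1}$.

\begin{proposition}\label{key}
There are $t_*,\kappa,C_0>0$ with the following property. If $r$ is admissible from $t_0\ge t_*$ and $t_0\le t_1<t_2$, then
\begin{equation}\label{pressure}
\int_{t_1}^{t_2}\!\!\int_{\{\delta\ge Lr\}}r^{1/2}\delta^{-5/2}\rho^m\le C_0\big(1+(t_2-t_1)r^{-k-2-\kappa}\big).
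\end{equation}
Moreover, there are functions $a_{ij}(t)\in[c,M]$, independent of $t_1$ and $t_2$, such that
\begin{multline}\label{motion}
\Big|x_j(t_2)-x_j(t_1)-\sum_{i\ne j}\int_{t_1}^{t_2}a_{ij}\nabla W(x_j-x_i)\,dt\Big|\\ \le C_0r\Big(1+(t_2-t_1)\big(r^{-k-2-\kappa}+d_*(t_0)^{-k-2}\big)\Big).
\end{multline}
\end{proposition}

\begin{proof}
No constant in this proof depends on $r$ or $t_0$.

\emph{Step 1: a superharmonic weight.} Define
\[
\Gamma=\sum_j\Big(\frac{4r}{|x-z_j|}\Big)^{1/2},\qquad \phi=1-(1-\Gamma)_+^{N+3},\qquad w=(1-\Gamma)_+^{N+1}r^{1/2}\delta^{-5/2}.
\]
Then $\Gamma\ge1$ on $\{\delta\le4r\}$ and $\Gamma\le1/2$ on $\{\delta\ge Lr\}$. In particular $\{w>0\}\subset\Omega(t)$. We have
\begin{equation}\label{phi}
-\Delta\phi\ge cw,\qquad |D^2\phi|\le Cw,\qquad |\nabla\phi|+r^{k+1}|\partial_t\phi|\le C\delta w .
\end{equation}
The upper bounds follow by differentiation. For the lower bound, write
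\[
-\Delta\phi=(N+3)(1-\Gamma)_+^{N+1}\big[(1-\Gamma)(-\Delta\Gamma)+(N+2)|\nabla\Gamma|^2\big].
\]
Since $N\ge3$, we have $-\Delta\Gamma\ge cr^{1/2}\delta^{-5/2}$, and this suffices where $\Gamma\le1/2$. Where $1/2<\Gamma<1$ we have $4r<\delta<Lr$. If $A_0$ is large, the nearest center dominates $\nabla\Gamma$ there, so $|\nabla\Gamma|\ge c/r$.

The function $(r^2w)^{1/(N+1)}$ has Lipschitz constant at most $C/r$. Hence, on any segment $[x,y]$,
\begin{equation}\label{segment}
\sup_{[x,y]}w\le C\min\{w(x),w(y)\}+Cr^{-2}(|x-y|/r)^{N+1}.
\end{equation}

\emph{Step 2: terms that are linear in $\rho$.} Let $\sigma=r^{-\kappa}$. We claim that, if $\kappa>0$ is small, then for every $\eps>0$
\begin{equation}\label{linear}
(\sigma r)^{-k-1}\int\delta w\rho\le\eps\int w\rho^m+C_\eps r^{-k-2-\kappa}.
\end{equation}
Let $K=\sigma^{-k-2}$. On $\{\delta\ge Kr\}$ we have $\delta w\le(Kr)^{-1}$, so this region contributes at most $M\sigma r^{-k-2}$. By Young's inequality, with $m'=m/(m-1)$, the region $\{\delta<Kr\}$ contributes at most $\eps\int w\rho^m$ plus
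\[
C_\eps r^{-2}(Kr)^N\big(\sigma^{-k-1}Kr^{-k}\big)^{m'}=C_\eps r^{-k-2}\sigma^{-\beta}r^{-\frac{k-a}{m-1}} .
\]
Since $k>a$, the claim follows.

\emph{Step 3: the attraction.} Let $B^j=B_{Lr}(z_j)$ and
\[
F_j=\sum_{i\ne j}\int_{B^j}\int_{B^i}\nabla W(x-y)\rho(x)\rho(y)\,dy\,dx .
\]
Suppose that $|D^2\psi|\le Cw$ and $|\nabla\psi-e\mathbf 1_{B^j}|\le C\delta w$, for some $j$ and some vector $e$ with $|e|\le1/r$. We claim that, given $\eps>0$, for $t_*$ large enough
\begin{equation}\label{attr}
\Big|\cS(\nabla\psi)-\int\rho^m\Delta\psi-e\cdot F_j\Big|\le\eps\int w\rho^m+C_\eps r^{-k-2-\kappa}.
\end{equation}
By \eqref{segment}, the pairs with $|x-y|\le\sigma r$ contribute to the double integral in $\cS$ at most
\[
C\iint\min\{w(x),w(y)\}W\rho\rho+C\sigma^{N+1-k}r^{-k-2}\le C\|\rho\|_{L^q(\Omega(t))}^{2-m}\int w\rho^m+Cr^{-k-2-\kappa}.
\]
Here we applied \eqref{HLS} to $\rho\mathbf 1_{\{w>h\}}$ and integrated over $h>0$. The coefficient of $\int w\rho^m$ is small by \eqref{dust}.

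The remaining pairs contribute $\iint_{|x-y|>\sigma r}\nabla\psi(x)\cdot\nabla W(x-y)\rho\rho$. Replacing $\nabla\psi$ by $e\mathbf 1_{B^j}$ costs at most a constant times the left side of \eqref{linear}. After this replacement, the points $y\in B^j$ contribute zero by antisymmetry, and the points $y\in B^i$, $i\ne j$, contribute $e\cdot F_j$. If $\delta(y)\ge Lr$, $x\in B^j$ and $|x-y|>\sigma r$, then $|x-y|\ge c\sigma\delta(y)$, and so
\[
|e\cdot\nabla W(x-y)|\le Cr^{-1}(\sigma\delta(y))^{-k-1}\le C(\sigma r)^{-k-1}\delta(y)w(y).
\]
Thus \eqref{linear} yields \eqref{attr}.

\emph{Step 4: conclusion.} By \eqref{phi}, \eqref{linear}, and \eqref{attr} with $e=0$,
\[
\frac d{dt}\int\phi\rho\le-c\int w\rho^m+Cr^{-k-2-\kappa}.
\]
Since $0\le\int\phi\rho\le M$, the quantity $\cE=\int w\rho^m+r^{-k-2-\kappa}$ satisfies
\begin{equation}\label{E}
\int_{t_1}^{t_2}\cE\le C\big(1+(t_2-t_1)r^{-k-2-\kappa}\big).
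\end{equation}
This contains \eqref{pressure}.

Take $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Put $\zeta_j=\zeta((x-z_j)/(Lr))$ and
\[
n_j=\int\zeta_j\rho\ge\frac{\mu_0}2,\qquad p_j=\int(x-z_j)\zeta_j\rho,\qquad b_j=z_j+\frac{p_j}{n_j}.
\]
We apply \eqref{attr} to $\zeta_j$ and to the components of $(x-z_j)\zeta_j/r$, and we use \eqref{linear} for the terms containing $\partial_t\zeta_j$. This gives
\[
|\dot n_j|\le C\cE,\qquad |\dot p_j+n_j\dot z_j-F_j|\le Cr\cE .
\]
As $|p_j|\le Cr$, we get $|\dot b_j-F_j/n_j|\le Cr\cE$ and $|b_j-x_j|\le Cr$. Finally,
\[
\frac{F_j}{n_j}=\sum_{i\ne j}a_{ij}\nabla W(x_j-x_i)+O\big(r\,d_*(t_0)^{-k-2}\big),\qquad a_{ij}=\frac1{n_j}\int_{B^i}\rho\int_{B^j}\rho .
\]
Integrating in time and using \eqref{E}, we obtain \eqref{motion}.
\end{proof}

Admissibility now propagates from small scales to large ones.

\begin{lemma}\label{speed}
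There are $r_1,\eps_1>0$ such that, for all large $t_0$, every finite $r\in[r_1,\eps_1d_*(t_0)]$ is admissible from $t_0$.
\end{lemma}

\begin{proof}
We may assume $C_0\ge1$. Let $K=4C_0$, and suppose that $r\ge r_1$ is admissible and $Kr\le\eps_1d_*(t_0)$. By \eqref{motion}, in a time interval of length at most $(Kr)^{k+2}$ each center moves by at most
\[
C\eps_1^{k+1}Kr+C_0r\big(1+K^{k+2}r_1^{-\kappa}+\eps_1^{k+2}\big).
\]
This is at most $Kr$ if $r_1$ is large and $\eps_1\le1/A_0$ is small. So $Kr$ is admissible. Since $\dot x_j\to0$ and $d(t)\to\infty$, all $r\in[r_1,Kr_1]$ are admissible when $t_0$ is large. The lemma follows by induction.
\end{proof}

\begin{proposition}\label{J}
We have $J\le1$.
\end{proposition}

\begin{proof}
Suppose that $J\ge2$. Let $t_n$ minimize $d$ on $[n,\infty)$, so that $d_n:=d(t_n)=d_*(t_n)\to\infty$. Along a subsequence we may assume that $d_n=|x_1(t_n)-x_2(t_n)|$. For $t\ge0$ put
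\[
y_j^n(t)=\frac{x_j(t_n+d_n^{k+2}t)-x_1(t_n)}{d_n}.
\]
Then $|y_i^n-y_j^n|\ge1$ for $i\ne j$ and all $t\ge0$. By Lemma \ref{speed}, the radius $r_n=d_n^{(k+2)/(k+2+\kappa)}=o(d_n)$ is admissible from $t_n$. Hence \eqref{motion} gives
\[
y_j^n(t)=y_j^n(0)+\sum_{i\ne j}\int_0^ta_{ij}^n\nabla W(y_j^n-y_i^n)+o(1)
\]
locally uniformly in $t$, and the integrands are bounded. After extracting a subsequence, each $y_j^n$ either converges locally uniformly to a Lipschitz curve $y_j$, or tends locally uniformly to infinity. The first case includes $j=1,2$. The limit curves stay at mutual distance at least $1$, and they satisfy
\[
\dot y_j=\sum_{i\ne j}a_{ij}(t)\nabla W(y_j-y_i),\qquad c\le a_{ij}\le M,
\]
where the sum runs over the convergent indices.

Let $\ell(t)\ge1$ be the diameter of $\{y_j(t)\}$. If $\ell=|y_i-y_j|$ and $e=(y_i-y_j)/\ell$, then $e\cdot y_j\le e\cdot y_l\le e\cdot y_i$ for every $l$. So every term of $e\cdot(\dot y_i-\dot y_j)$ is nonpositive, and $\dot\ell\le-c\ell^{-k-1}$ for a.e. $t>0$. This is incompatible with $\ell\ge1$ on $[0,\infty)$.
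\end{proof}

\section{The spreading remainder: proof of Theorem \ref{main}}\label{rad}

If $J=1$, set $\xi=x_1$. Since $\cF(t)$ converges, \eqref{scaling} shows that $\mu_1(t)$ has a limit $\mu>0$. If $J=0$, set $\mu=0$ and $\xi=0$. In this case \eqref{pressure} holds with the single artificial center $x_1\equiv0$, because its proof uses only \eqref{dust}. In both cases
\begin{equation}\label{core}
\|\rho(t)-Q_\mu(\cdot-\xi(t))\|_p\to0\qquad(1<p<\infty),
\end{equation}
and all large $r$ are admissible from a fixed time $t_0$. Taking $r=t^{1/(k+2)}$ gives $\xi(t)=O(t^{1/(k+2)})$. Applying \eqref{pressure} with $r/17$ in place of $r$ gives
\begin{equation}\label{annulus}
\int_{t_0}^T\!\!\int_{r\le|x-\xi(t)|\le2r}\rho^m\le C(r^2+Tr^{-k})\qquad\text{for all large $r$ and all }T>t_0 .
\end{equation}

We follow the rescaling method for the porous medium equation \cite[Chapter 18]{Va}. The function $\rho_\lambda(t,x)=\lambda^N\rho(\lambda^{a+2}t,\lambda x)$ has mass $M$ and solves
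\begin{equation}\label{resc}
\partial_t\rho_\lambda=\nabla\cdot\big(\rho_\lambda^{m-1}(m\nabla\rho_\lambda-V_\lambda)\big),\qquad V_\lambda=\lambda^{a-k}\rho_\lambda^{2-m}\nabla W*\rho_\lambda .
\end{equation}
Write $E_b=\{|x|>b\}$ and $p_0=3-m\in(1,2)$.

\begin{lemma}\label{exterior}
Let $b>0$ and $0<\tau<T$. As $\lambda\to\infty$, the functions $\rho_\lambda$ stay bounded in $L^\infty(\tau,T;L^{p_0}(E_b))\cap L^2(\tau,T;H^1(E_b))$, and $V_\lambda\to0$ in $L^2((\tau,T)\times E_b)$.
\end{lemma}

\begin{proof}
Write $f=\rho_\lambda$. Constants may depend on $b,\tau,T$. Since $a<k$, we have $\xi(\lambda^{a+2}t)=o(\lambda)$. Hence, by \eqref{dust},
\[
\lambda^{a-k}\|f(t)\|_{L^q(E_b)}^{2-m}=\|\rho(\lambda^{a+2}t)\|_{L^q(E_{\lambda b})}^{2-m}\to0\qquad\text{uniformly on }[\tau,T].
\]
Let $b\le b'\le2b$ and $0<h\le b$. Take a cutoff $\chi$ which equals $0$ on $B_{b'}$ and $1$ on $E_{b'+h}$. Applying \eqref{H2} to $\chi f$, we find that on $E_{b'+2h}$
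\[
|V_\lambda|\le o(1)\,\cM|\nabla(\chi f)|+C\lambda^{a-k}f^{2-m}(h|x|)^{-k-1}.
\]
Moreover $f^{2(2-m)}|x|^{-2k-2}\le f^2+|x|^{-(2k+2)/(m-1)}$, and the last function is integrable on $E_b$. Thus, uniformly in $b'$, $h$ and $t$,
\begin{equation}\label{V}
\int_{E_{b'+2h}}|V_\lambda|^2\le o(1)\Big[\int_{E_{b'}}|\nabla f|^2+h^{-\beta}\Big(1+\int_{E_{b'}}f^2\Big)\Big].
\end{equation}
Testing \eqref{resc} with $\eta^2f^{2-m}$, where $\eta\ge0$ is a cutoff, gives
\begin{equation}\label{cacc}
\frac d{dt}\int\eta^2f^{p_0}+c\int\eta^2|\nabla f|^2\le C\int\big(|\nabla\eta|^2f^2+\eta|\partial_t\eta|f^{p_0}+\eta^2|V_\lambda|^2\big).
\end{equation}
We also have $f^{p_0}\le f+f^2$, and Nash's inequality
\begin{equation}\label{nash}
\int_{E_{b'}}f^2\le\eps\int_{E_{b'}}|\nabla f|^2+C\eps^{-N/2}M^2\qquad(0<\eps<1).
\end{equation}

For small $h_0$ and $0\le h\le h_0$, let $G(h)=\int_{\tau+h}^T\int_{E_{b+h}}|\nabla f|^2$, which is finite. For large $\lambda$, \eqref{V}--\eqref{nash} imply
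\[
G(h')\le\tfrac12G(h)+C(h'-h)^{-\beta}\qquad(0\le h<h'\le h_0).
\]
The standard iteration \cite[Lemma 6.1]{Gi} gives $G(h_0)\le C$, with $C$ independent of $\lambda$. Since $b$, $\tau$ and $h_0$ are arbitrary, the remaining assertions follow from \eqref{V}--\eqref{nash}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the second moment.} Lemma \ref{exterior} with $b=\tau=1$, $T=2$ and $\lambda=t^{1/(a+2)}$ gives
\[
\int_t^{2t}\!\!\int_{|x|>t^{1/(a+2)}}\rho^m\le Ct^{2/(a+2)}\qquad\text{for large }t .
\]
The function $\psi=(|x|-T^{1/(a+2)})_+^2$ is convex, so $\cS(\nabla\psi)\le\int\rho^m\Delta\psi$. We integrate over $[0,T]$ and sum the previous bound over dyadic time intervals. The result is
\begin{equation}\label{moment}
\int|x|^2\rho(T)\le C(1+T)^{2/(a+2)} .
\end{equation}

\emph{Step 2: the limit and its mass.} By Lemma \ref{exterior}, the flux in \eqref{resc} is bounded in $L^{2/m}((\tau,T)\times E_b)$. By the Aubin--Lions lemma, every sequence $\lambda\to\infty$ has a subsequence along which $\rho_\lambda\to f$ in $L^2_{\rm loc}((0,\infty)\times(\R^N\setminus\{0\}))$. Away from the origin the convergence also holds weakly at each fixed time, and $\partial_tf=\Delta f^m$ there. From \eqref{annulus} and \eqref{moment},
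\begin{equation}\label{limit}
\int_0^T\!\!\int_{b<|x|<2b}f^m\le Cb^2\quad(b>0),\qquad\int|x|^2f(t)\le Ct^{2/(a+2)} .
\end{equation}

By \eqref{annulus} and H\"older's inequality, the mass of $\rho$ in $\{r\le|x-\xi|\le2r\}$, averaged over the time interval $[t_0,\lambda^{a+2}T]$, is at most $C_T((r/\lambda)^{a+2}+r^{a-k})^{1/m}$. Summing over dyadic $r$, we see that the averaged mass in $\{r_2\le|x-\xi|\le2\lambda b\}$ is at most
\[
C_T\big(b^{(a+2)/m}+r_2^{-(k-a)/m}\big).
\]
By \eqref{core}, the mass in $B_{r_2}(\xi(t))$ tends to $\mu$ for each $r_2\ge R$. We let $\lambda\to\infty$, then $r_2\to\infty$ and $b\to0$. Since \eqref{moment} prevents any loss at infinity, $\int f(t)=M-\mu$ for a.e. $t$.

\emph{Step 3: identification.} Let $\psi\in C_c^\infty((0,\infty)\times\R^N)$. We test the equation for $f$ with $(\psi(t,x)-\psi(t,0))\chi(x/b)$, where $\chi=0$ on $B_1$ and $\chi=1$ outside $B_2$. This is allowed because $f$ and $f^m$ are integrable on $(\tau,T)\times E_b$. By \eqref{limit}, $f^m$ is integrable near the origin and the terms with derivatives of $\chi$ are $O(b)$. As the mass of $f$ is constant, we conclude that $\partial_tf=\Delta f^m$ in distributions on all of $(0,\infty)\times\R^N$. By \eqref{limit}, the initial trace of $f$ is $(M-\mu)\delta_0$.

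Nonnegative distributional solutions of the porous medium equation in $L^m_{\rm loc}$ are continuous \cite{DK2}, and continuous nonnegative solutions are determined by their initial trace \cite{DK1}. Therefore $f=\cB_{M-\mu}$.

\emph{Step 4: strong convergence.} Let $0\le\eta\in C_c^\infty(\R^N\setminus\{0\})$. Along a further subsequence, $\eta\rho_\lambda(t)\to\eta f(t)$ in $L^2$ for a.e. $t<1$. For such $t$, \eqref{cacc} yields
\[
\limsup_{\lambda\to\infty}\int\eta^2\rho_\lambda(1)^{p_0}\le\int\eta^2f(t)^{p_0}+C\int_t^1\!\!\int|\nabla\eta|^2f^2 .
\]
Letting $t\to1$, we see that the weak convergence of $\rho_\lambda(1)$ to $\cB_{M-\mu}(1)$ is strong in $L^{p_0}_{\rm loc}(\R^N\setminus\{0\})$. The limit does not depend on the subsequence.

In the original variables, $\rho(t)-\cB_{M-\mu}(t)\to0$ in $L^1$ on each annulus $b\le|x|t^{-1/(a+2)}\le1/b$. By \eqref{core}, $\rho(t)-Q_\mu(\cdot-\xi(t))\to0$ in $L^1(B_R(\xi(t)))$. These two regions are disjoint for large $t$, and the mass they carry together in the limit tends to $M$ as $b\to0$. This proves the convergence in $L^1$. The case $p>1$ follows from Proposition \ref{bounded}.
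\end{proof}

\begin{remark}
By \eqref{scaling}, the critical norm $\|\rho(t)\|_q$ of every global solution converges either to $0$ or to the universal number $\|Q_1\|_q$. The first case occurs if and only if $\cF(t)<\cF[Q_M]$ for some $t$. In the second case, $\mu$ is determined by $\cF[Q_\mu]=\lim_{t\to\infty}\cF(t)$.
\end{remark}

\section{The diffusion-dominated regime: proof of Theorem \ref{radial}}\label{dd}

In this section $0<s<1$ and $m_c<m\le2$, so that $a>k$. We write $\omega=|\mathbb S^{N-1}|$.

\begin{lemma}\label{ham}
Let $0\le f\in L^1\cap L^\infty\cap H^1$ be radial, and let $\mathsf M(r)=\int_{B_r}f$. For every $r>0$,
\[
A(r):=-\int_r^\infty f(y)\,(W*f)'(y)\,dy\ \ge\ c\int_r^\infty\frac{\mathsf M(y)\,(\mathsf M(y)-\mathsf M(r))}{y^{N+k+1}}\,dy .
\]
\end{lemma}

\begin{proof}
Let $\chi_\eps$ be Lipschitz and nondecreasing, equal to $0$ on $[0,r-\eps]$ and to $1$ on $[r,\infty)$. Put $g(x)=\chi_\eps(|x|)|x|^{-N}$. Symmetrizing $\int f\,g\,x\cdot\nabla W*f$, we get
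\[
A(r)=\lim_{\eps\to0}\frac k{4\omega}\iint\Big(g(x)+g(y)+\frac{(g(x)-g(y))(|x|^2-|y|^2)}{|x-y|^2}\Big)W(x-y)f(x)f(y).
\]
The bracket is bounded below independently of $\eps$. So the pairs with a point in $B_r\setminus B_{r-\eps}$ contribute at least $-o(1)$. If $|y|\le r-\eps$ and $|x|\ge r$, the bracket is at least $|x|^{-N}$. With $f_1=f\mathbf 1_{\{|x|>r\}}$, this shows that
\[
A(r)\ge\mathcal Q(f_1)+c\,\mathsf M(r)\int|x|^{-N-k}f_1 .
\]
Here $\mathcal Q$ is the quadratic form above with $g=|x|^{-N}$. By Fubini's theorem, it remains to prove that
\begin{equation}\label{Qf}
\mathcal Q(f_1)\ge c\int_0^\infty\Big(\int_{B_y}f_1\Big)^2y^{-N-k-1}\,dy .
\end{equation}

The form $\mathcal Q$ is continuous on $L^{m_S}(\{|x|>r\})$. So we may assume that $f_1$ is smooth and compactly supported, in which case $\mathcal Q(f_1)=-\int_0^\infty f_1(W*f_1)'$. The $s$-harmonic extension of $W*f_1$ is
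\[
U(x,y)=c_{N,s}\int(|x-z|^2+y^2)^{-k/2}f_1(z)\,dz .
\]
It satisfies $\dv(y^{1-2s}\nabla U)=0$ and $-d_s\lim_{y\to0}y^{1-2s}U_y=f_1$, with $d_s>0$. Following \cite{CS,FLS}, write $\varrho=|x|$ and set $H(\varrho)=\frac{d_s}2\int_0^\infty y^{1-2s}(U_\varrho^2-U_y^2)\,dy$. An integration by parts in $y$ gives
\[
H'=-d_s\frac{N-1}\varrho\int_0^\infty y^{1-2s}U_\varrho^2\,dy-f_1(W*f_1)' .
\]
Since $H(\infty)=0$, we obtain $\mathcal Q(f_1)\ge-H(0)=\frac{d_s}2\int_0^\infty y^{1-2s}U_y(0,y)^2\,dy$. The formula for $U$ shows that $|U_y(0,y)|\ge cy^{-k-1}\int_{B_y}f_1$, and \eqref{Qf} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
For a large constant $\Lambda\ge1$, define
\[
\theta(t,r)=\int_{|x|>r}\rho(t),\qquad\bar\theta(r)=M\min\{1,\Lambda/r\},\qquad Z(t,r)=\int_r^\infty(\theta-\bar\theta)\,y^{1-N}dy .
\]
By Markov's inequality, $Z(0,\cdot)\le0$ if $\Lambda$ is large. We claim that $Z\le0$ at all times.

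The equation gives $\partial_tZ=\omega(\rho^m-A)$, where $A$ is as in Lemma \ref{ham} with $f=\rho(t)$. By radial symmetry and \eqref{fourier}, this derivative belongs to $L^1_{\rm loc}([0,\infty);C_0([\Lambda,\infty)))$. The function $Z(t,\cdot)$ is nondecreasing on $(0,\Lambda]$ and vanishes at infinity. Hence $z(t)=\sup_{r>0}Z(t,r)\ge0$ is absolutely continuous. For a.e. $t$ with $z(t)>0$, the supremum is attained at some $r\ge\Lambda$, and $\dot z\le\partial_tZ(t,r)$.

At this point, the first-order condition and the second-order condition from the right read
\[
\theta(t,r)=\vartheta:=M\Lambda/r,\qquad \omega\rho(t,r)\le\vartheta r^{-N}.
\]
In particular $\rho^m(t,r)\le C\vartheta r^{-N-a}$, with $C$ independent of $\Lambda$. Moreover,
\[
\int_r^\infty(\vartheta-\theta(t,y))\,y^{1-N}dy=2c_0\vartheta r^{2-N}-z,\qquad 2c_0=\frac1{N-2}-\frac1{N-1}.
\]

If $z>c_0\vartheta r^{2-N}$, then $A\ge0$ gives $\dot z\le C\vartheta r^{-N-a}\le Cz$.

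If $z\le c_0\vartheta r^{2-N}$, the last integral is at least $c_0\vartheta r^{2-N}$. The function $\vartheta-\theta(t,y)=\mathsf M(y)-\mathsf M(r)$ is nondecreasing and takes values in $[0,\vartheta]$. So it is at least $c\vartheta$ for $y\ge Kr$, where $c$ and $K$ depend only on $N$. For these $y$ we also have $\mathsf M(y)\ge M-\vartheta+c\vartheta\ge cM$. Lemma \ref{ham} then gives
\[
\dot z\le\vartheta r^{-N}(Cr^{-a}-cr^{-k})\le0,
\]
provided that $\Lambda$ is large, because $a>k$.

In both cases $\dot z\le Cz$. Hence $z\equiv0$, which is the claim. As $\theta$ is nonincreasing in $r$, the inequality $Z(t,r/2)\le0$ implies $\theta(t,r)\le C/r$.

The Hardy--Littlewood--Sobolev inequality gives $\cI\le C\cU^{k/a}$, so $\cU$ is bounded. By Lemma \ref{moser} and the tail bound, Lemma \ref{good} applies. Every weak limit of $f_n$ is radial and has mass $M$ by the tail bound, so it equals $Q_M$. The convergence is strong in $L^m$ by Rellich's theorem and the tail bound. By \eqref{near} and uniform convexity, $\rho(t)\to Q_M$ in $L^m$. Convergence in $L^p$ for $1\le p<\infty$ follows from the tail bound and the $L^\infty$ bound.
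\end{proof}

\end{document}
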